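\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The constant in Mott's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the leading term, constant included, of the low frequency conductivity $\sigma(\nu)$ of the Anderson model in the localized regime. The restriction of the Green function to two sites is, as a function of the energy, a matrix Riccati flow. We continue it through its explosions and express the conductivity by the flux of double explosions. On $\Z^d$, $d\ge2$, we find $\sigma(\nu)\sim\frac{\pi(d+2)}4\rho^2m\,\nu^2\log^{d+1}(1/\nu)$, where $\rho$ is the density of states and $m$ is a second moment of the limit shape of the level sets of the Green function. This holds after averaging $\log\nu$ over a window whose width is a power of $\log\log(1/\nu)$. On a wire of any width no such window is needed, and the constant is $\pi\rho^2/(2\gamma^3)$, where $\gamma$ is the smallest positive Lyapunov exponent.
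\end{abstract}

\maketitle

\section{Introduction}

Mott argued in 1968 \cite{Mo} that an Anderson insulator absorbs radiation of low frequency $\nu$ through rare pairs of resonant localized states, at a distance of order $\log(1/\nu)$ from each other. For the real part of the zero temperature conductivity in dimension $d$, this gives
\begin{equation}\label{mott}
\sigma(\nu)\sim \mathrm{const}\cdot\rho^2\,\nu^2\log^{d+1}(1/\nu)\,,
\end{equation}
where $\rho$ is the density of states at the Fermi energy. The formula has been rederived in the physics literature by several methods, see \cite{Be} for weakly disordered chains and \cite{KLP,ISOF} for refinements of Mott's argument.

Its mathematical study was opened by Klein, Lenoble and M\"uller \cite{KLM}. They defined the conductivity as a measure and proved an upper bound of order $\nu^2\log^{d+2}(1/\nu)$ (see also \cite{KM,CGH}). They left open whether the true exponent is $d+1$ or $d+2$, that is, whether resonant pairs fill a shell or a ball. To our knowledge, no asymptotic formula has been published since.

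In this paper, we determine the constant in \eqref{mott}. For $d\ge2$ it is given by the limit shape of the level sets of the Green function. In this case we fall short of a pointwise statement: the formula holds near every small frequency, but only after $\log\nu$ is averaged over a window of width $(\log\log(1/\nu))^{400}$. For wires with any number of channels we prove it without this window. The results are stated in Section \ref{sec-main}.

A related picture appears in the work of Allez and Dumaz \cite{AD}, which builds on \cite{Ha,BV}. They study a symmetric matrix process with a Riccati drift, whose eigenvalues escape to infinity in finite time. Restarting each of them from the opposite end of the line produces a steady state which carries a flux, and this flux is the coefficient of the $1/x^2$ tails of the stationary density. Similar fluxes arise twice below. In Section \ref{sec-pairs} the time is the energy: the flux of explosions is the density of states, and Mott's pairs are double explosions of a $2\times2$ matrix. In Section \ref{sec-wire} the time is the position along a wire, and conservation of a stationary flux gives the number of pairs with a prescribed tunnelling amplitude. For $d\ge2$ there is no Markov structure in space. We replace it in Section \ref{sec-lattice} by an approximate monotonicity of the flux of volume through the level sets of the Green function, which comes from an inequality of Kneser \cite{Kn}.

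Open questions are collected in Section \ref{sec-conclusion}. The formula for double explosions is proved in Section \ref{sec-proof}, and the estimates on Green functions used throughout are in Appendix \ref{app}.

\section{Conductivity of the Anderson model}

We work on the nearest neighbour graph $\G=\Z^d\times\{1,\dots,W\}$ in two cases: the \emph{lattice} ($d\ge2$, $W=1$) and the \emph{wire} ($d=1$, $W\ge1$). We write $|x-y|$ for the graph distance and $x_1$ for the first coordinate of $x$. The letter $o$ always ranges over the $W$ sites above the origin of $\Z^d$. The Hamiltonian is
\[
(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x)\,,
\]
where the $V_x$ are independent, with a common density $p$ of compact support and bounded variation. Uniform distributions are allowed. Translating $p$, we put the Fermi energy at $0$.

Let $G(x,y;z)$ be the kernel of $(H-z)^{-1}$ and let $P_I=\one_I(H)$. As in \cite{KLM}, we assume that there are an open interval $J\ni0$ and constants $s_0\in(0,1)$, $C,\kappa>0$ such that
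\begin{equation}\label{loc}
\E|G(x,y;E+i\eta)|^{s_0}\le Ce^{-\kappa|x-y|}\,,\qquad E\in J,\ \eta\ne0\,.
\end{equation}
This is the usual localization condition. It is known at large disorder and at extreme energies \cite{AM}, and wherever a multiscale analysis can be performed \cite{ASFH}, which on a wire is at every energy \cite{KLS}. The constants $C,c>0$ may change from line to line.

The correlation measure $K$ is the positive Radon measure on $\{(E,E')\in J^2:E<E'\}$ given, for disjoint intervals $I$ and $I'$, by
\begin{equation}\label{defK}
K(I\times I')=\sum_o\E\|P_{I'}x_1P_I\delta_o\|^2=-\frac12\sum_{o,x}x_1^2\,\E\big[P_I(o,x)P_{I'}(o,x)\big]\,.
\end{equation}
For the second equality, expand the square and write $2x_1y_1=x_1^2+y_1^2-(x_1-y_1)^2$. The first two terms disappear since $P_IP_{I'}=0$, and stationarity together with $P_I^2=P_I$ gives the result. The sums converge by \eqref{proj}.

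The conductivity measure of \cite{KLM} has no atom at $0$, and at small positive frequencies it is given by the Kubo--Greenwood formula
\begin{equation}\label{kubo}
\Sigma(B)=\pi\int_{E\le0<E'}(E'-E)\,\one_B(E'-E)\,K(dE,dE')\,.
\end{equation}
Formally $\Sigma(d\nu)=\sigma(\nu)d\nu$. The quantity bounded in \cite{KLM} is $\bar\sigma(\nu)=\Sigma([0,\nu])/\nu$.

\section{Riccati flow and resonant pairs}\label{sec-pairs}

Take first a finite volume and a set $S$ of sites. Let $\Phi(E)$ be the matrix whose columns $\phi_y$, $y\in S$, are equal to $\delta_y$ on $S$ and solve $(H-E)\phi_y=0$ outside $S$. Let $Z(E)$ be the restriction of the Green function to $S$. By the Schur complement formula, $M=Z^{-1}$ satisfies $M'=-\Phi^T\Phi$, that is,
\begin{equation}\label{riccati}
Z'(E)=Z(E)\,\Phi(E)^T\Phi(E)\,Z(E)\,,\qquad \Phi^T\Phi\ge I\,.
\end{equation}
The eigenvalues of $Z$ increase, explode at $+\infty$ and restart from $-\infty$. The explosions take place at the eigenvalues of $H$.

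We now return to $\G$. By Lemma \ref{lem-local}, $G(x,y;z)$ has a real limit $G(x,y)$ in probability as $z\to0$. We set
\[
A_x=V_x-\frac1{G(x,x)}\,,\qquad w_x=p(A_x)\,,\qquad t_{xy}=\frac{|G(x,y)|}{\|G\delta_x\|\,\|G\delta_y\|}\,.
\]
The variable $A_x$ does not depend on $V_x$, so the density of $G(x,x)$ has the tails $\E w_x/y^2$ as $y\to\pm\infty$. As in \cite{AD}, this coefficient is the flux of explosions.

\begin{lemma}
The density of states measure $\sum_o\E P_{dE}(o,o)$ has a continuous density on $J$. Its value at $0$ is $\rho=\sum_o\E w_o$.
\end{lemma}

\begin{proof}
For $\Im z>0$, write $G(o,o;z)=1/(V_o-A_o(z))$ and integrate over $V_o$. We get $\pi^{-1}\E\,\Im G(o,o;z)=\E\,\tilde p(A_o(z))$, where $\tilde p$ is the Poisson extension of $p$. As $z\to E\in J$, $A_o(z)$ converges in probability to a real variable. By Lemma \ref{lem-small}, this variable is almost surely a continuity point of $p$. Thus the Poisson integral of the measure extends continuously to $J$.
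\end{proof}

To describe double explosions, we fix a smooth function $F\ge0$ with compact support in $\{(\alpha,\beta):\alpha<\beta\}$ and put
\[
\nu=e^{-u}\,,\qquad K_u(F)=\nu^{-2}\int F(E/\nu,E'/\nu)\,K(dE,dE')\,.
\]
Let $e_-\le e_+$ be the eigenvalues of $\left(\begin{smallmatrix}\epsilon&\theta\\\theta&\epsilon'\end{smallmatrix}\right)$ and define
\[
k(\theta)=\iint F(e_-,e_+)\,\frac{\theta^2}{(e_+-e_-)^2}\,d\epsilon\,d\epsilon'\,,\qquad
n_{ox}(u)=\E\big[w_ow_x\,k(e^ut_{ox})\big]\,.
\]
The function $k$ is smooth, even, compactly supported and $O(\theta^2)$ at the origin. With $\omega=e_+-e_-$, the image of $d\epsilon\,d\epsilon'$ is $2\omega(\omega^2-4\theta^2)^{-1/2}de_-de_+$ on $\{\omega>2|\theta|\}$. Hence
\begin{equation}\label{kint}
\int_0^\infty k(\theta)\,\frac{d\theta}\theta=\frac12\int F\,.
\end{equation}
Since $HG\delta_x=\delta_x$, we have $\|G\delta_x\|\ge c$. So \eqref{loc} gives $n_{ox}(u)\le Ce^{s_0u-\kappa|x-o|}$, and the sums below may be restricted to $|x-o|\le C_1u$, for any large constant $C_1$.

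\begin{proposition}\label{prop-pairs}
For $u$ large,
\[
\Big|K_u(F)-\frac12\sum_{o,x}x_1^2\,n_{ox}(u)\Big|\le Cu^{5/4}\sum_{o,x}n_{ox}(u)+Cu\,.
\]
\end{proposition}

The proof is given in Section \ref{sec-proof}. The weights $w_o$ and $w_x$ are the explosion rates at the two sites, and $t_{ox}$ is the tunnelling amplitude between them. The point is that the right hand side involves the single energy $0$.

From now on, a quantity is \emph{negligible} if it is $O(u^{-n})$ for every $n$. An event is negligible if its probability is.

\section{Conductivity at low frequency}\label{sec-main}

\begin{theorem}\label{thm-lattice}
Let $\G=\Z^d$, $d\ge2$, and assume \eqref{loc}. The limit
\[
\|x\|=-\lim_{n\to\infty}\frac1n\,\E\log|G(0,nx)|
\]
extends to a norm on $\R^d$. Let $\cB$ be its unit ball and $m=\int_\cB x_1^2\,dx$. If $h=h(\nu)$ satisfies $h\ge(\log\log(1/\nu))^{400}$ and $h=o(\log(1/\nu))$, then
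\[
\lim_{\nu\to0}\ \frac1{\log^{d+1}(1/\nu)}\ \frac1h\int_{e^{-h}\nu}^{\nu}\frac{\Sigma(d\omega)}{\omega^3}=\frac{\pi(d+2)}4\,\rho^2\,m\,.
\]
In particular, $\bar\sigma(\nu)\le C\nu^2\log^{d+1}(1/\nu)\,(\log\log(1/\nu))^{400}$ for all small $\nu$.
\end{theorem}

\begin{theorem}\label{thm-wire}
Let $\G$ be a wire and assume \eqref{loc}. Let $\gamma$ be the smallest positive Lyapunov exponent at energy $0$. For $0\le\alpha<\beta$,
\[
\lim_{\nu\to0}\frac{\Sigma((\alpha\nu,\beta\nu])}{\nu^3\log^2(1/\nu)}=\frac{\pi\rho^2}{2\gamma^3}\int_\alpha^\beta\omega^2\,d\omega\,.
\]
In particular, $\bar\sigma(\nu)/(\nu^2\log^2(1/\nu))\to\pi\rho^2/(6\gamma^3)$.
\end{theorem}

The average in Theorem \ref{thm-lattice} is the mean of $\sigma(\omega)/\omega^2$ with respect to $d\log\omega$. The number $400$ is not optimized. The two constants agree if one takes $d=1$ and $\|x\|=\gamma|x|$. They are positive when $\rho>0$, which for the uniform distribution on $\Z^d$ is the case inside the spectrum \cite{HM}. The exponent of the logarithm is then $d+1$, as Mott predicted.

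We shall prove the following two statements, for every $F$ as above. On a wire,
\begin{equation}\label{goal-wire}
\frac{K_u(F)}{u^2}\longrightarrow\frac{\rho^2}{2\gamma^3}\int F\,.
\end{equation}
On the lattice, uniformly for $\frac34(\log u)^{400}\le h\le2\sqrt u$,
\begin{equation}\label{goal-lattice}
\frac1{h\,u^{d+1}}\int_u^{u+h}K_v(F)\,dv\longrightarrow\frac{d+2}4\,\rho^2m\int F\,.
\end{equation}

Let us check that they imply the theorems. By positivity they extend to Riemann integrable $F$ with compact support off the diagonal. By \eqref{kubo}, \eqref{goal-wire} gives Theorem \ref{thm-wire} for $\alpha>0$, and a sum over dyadic intervals gives $\alpha=0$.

In \eqref{goal-lattice}, take $F=\pi(\beta-\alpha)^{-2}\one\{\alpha\le0<\beta,\ 1<\beta-\alpha\le e\}$. Then $\int F=\pi$, and $K_v(F)$ is the integral of $\omega^{-3}\Sigma(d\omega)$ over $(e^{-v},e^{1-v}]$. The integral in Theorem \ref{thm-lattice} therefore lies between $\int_{u+1}^{u+h}K_v(F)dv$ and $\int_u^{u+h+1}K_v(F)dv$. This settles $h\le\sqrt u$, and longer windows are cut into pieces. The bound on $\bar\sigma$ follows by taking the smallest $h$ and summing over dyadic intervals.

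\section{Stationary flux on a wire}\label{sec-wire}

\subsection{The Riccati chain with a source}
Let $H_n$ be the $W\times W$ matrix of $H$ in the slice $\{x_1=n\}$, and write $\hat\psi(n)=(\psi(n+1),\psi(n))\in\R^{2W}$. The equation $H\psi=0$ reads
\[
\hat\psi(n)=T_n\hat\psi(n-1)\,,\qquad T_n=\begin{pmatrix}H_n&-I\\I&0\end{pmatrix}\,,
\]
and $T_n$ preserves the standard symplectic form $\Omega$. If a family of solutions is described by $\psi(n+1)=Z_n\psi(n)$, then $Z_n=H_n-Z_{n-1}^{-1}$. This is a discrete version of the process of \cite{AD}. To continue it through infinity, we identify $Z_n$ with its graph, a point of the compact manifold of Lagrangian subspaces.

A source term translates this graph. Let $\cX$ be the space of affine subspaces $\xi=v+\cL$, with $\cL$ Lagrangian and $v\notin\cL$. Let $|\xi|$ be the distance from $\xi$ to the origin. Dilations identify $\cX$ with $\cX_1\times(0,\infty)$, where $\cX_1=\{|\xi|=1\}$ is compact. The group $\mathrm{Sp}=\mathrm{Sp}(2W,\R)$ acts transitively on $\cX$ and commutes with dilations.

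We use two known facts. First, the values of $T_1$ generate a Zariski dense subgroup of $\mathrm{Sp}$, and the Lyapunov exponents satisfy $\gamma_1>\dots>\gamma_W=\gamma>0$ \cite{GM}. Second, consider the factor by which $T_n\cdots T_1$ multiplies volumes in an isotropic subspace of dimension $j$. Its logarithm differs from $n(\gamma_1+\dots+\gamma_j)$ by more than $\eps n$ with probability exponentially small in $n$, uniformly in the subspace \cite[Theorem 13.11]{BQ}.

Now $|\xi|$ is the norm of the linear form $\Omega(v,\cdot)$ on $\cL$. So $|g\xi|/|\xi|$ is the volume factor of $g$ on the kernel of this form, divided by its volume factor on $\cL$. Therefore
\begin{equation}\label{ld}
\sup_{\xi\in\cX_1}\P\big(\big|\log|T_n\cdots T_1\xi|+n\gamma\big|\ge\eps n\big)\le C_\eps e^{-c_\eps n}\,.
\end{equation}

\begin{lemma}\label{lem-ac}
For some $n_0$, the law of $\mathbf T=T_{n_0}\cdots T_1$ has a density on $\mathrm{Sp}$, and its support has an interior point.
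\end{lemma}

\begin{proof}
Let $Y_n$ be the Zariski closure of the set of products $T_n\cdots T_1$, the potentials taking all real values. It is irreducible and $TY_n\subset Y_{n+1}$. For large $n$ the dimension is constant, so $Y_{n+j}=gY_n$ for every product $g$ of length $j$. Thus $Y_n$ is invariant under all $g'^{-1}g$, where $g,g'$ are products of equal length. The algebraic group generated by these elements is infinite and is normalized by the transfer matrices. It is normal, hence equal to $\mathrm{Sp}$. So $Y_n=\mathrm{Sp}$, and the product map is a submersion outside a null set. Finally, $p$ has bounded variation, so it is positive on some interval.
\end{proof}

\subsection{The steady state}
Let $\Pi f(\xi)=\E f(T_1\xi)$ and $U_\xi(f)=\sum_{n\ge0}\Pi^nf(\xi)$. The measure $U_\xi$ is the steady state obtained by starting one new particle from $\xi$ at each step. The particles drift towards $|\xi|=0$ with a unit flux, and we send their starting point to infinity. The next lemma is a renewal theorem in the manner of \cite{Ke,GL}, proved by the classical argument of Choquet and Deny.

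\begin{lemma}\label{lem-renewal}
The masses $U_\xi\{r\le|\cdot|\le2r\}$ are bounded uniformly in $\xi$ and $r$. Every vague limit point of $U_\xi$ as $|\xi|\to\infty$ has the form $\mu\otimes dr/r$, with $\mu(\cX_1)=1/\gamma$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{ld} and the strong Markov property.

Let $f\in C_c(\cX)$ and $\Psi(\xi)=U_\xi(f)$. The function $\Psi$ is bounded, and $\Psi=\Pi\Psi=\Pi^{n_0}\Psi$ for large $|\xi|$. For such $\xi$, the difference $|\Psi(g\xi)-\Psi(\xi)|$ is bounded by a constant times the total variation distance between the laws of $\mathbf Tg$ and $\mathbf T$. By Lemma \ref{lem-ac} this tends to $0$ as $g\to I$. So the functions $\Psi(r\,\cdot)$ are locally equicontinuous as $r\to\infty$.

Fix $b>1$, and take a sequence $\xi_j$ realizing
\[
\delta=\limsup_{|\xi|\to\infty}\big(\Psi(b\xi)-\Psi(\xi)\big)\,.
\]
We may assume that $\xi_j/|\xi_j|\to\xi_*$ and that $\Psi(|\xi_j|\,\cdot)\to\Psi_*$ locally uniformly. The function $\Psi_*(b\,\cdot)-\Psi_*$ is continuous, invariant under $\Pi$, and attains its maximum $\delta$ at $\xi_*$. It is thus equal to $\delta$ on the orbit of $\xi_*$ under the semigroup generated by the support of $T_1$.

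This semigroup contains a set $g\mathcal N$, with $\mathcal N$ a neighbourhood of $I$. By compactness there is $\eps>0$ such that $\mathcal N\xi\supset[1,1+\eps]\xi$ for every $\xi$. If the orbit contains $[1,R]\xi$, it therefore contains $[1,R(1+\eps)]g\xi$. So it contains progressions $\xi,b\xi,\dots,b^N\xi$ of any length. This gives $N\delta\le2\sup|\Psi|$, hence $\delta\le0$. The same holds for $-f$. Limit points are thus invariant under dilations, and have the form $\mu\otimes dr/r$.

The mass of $\mu$ is fixed by the flux. Let $\chi$ be a continuous function of $|\xi|$, equal to $1$ near $0$ and to $0$ near infinity. Then $\Pi^n\chi-\chi$ has compact support, and by telescoping $U_\xi(\Pi^n\chi-\chi)=n$ for large $|\xi|$. In the limit,
\[
n=-\int_{\cX_1}\E\log|T_n\cdots T_1\xi|\;\mu(d\xi)\,.
\]
Dividing by $n$ and using \eqref{ld}, we get $\gamma\,\mu(\cX_1)=1$.
\end{proof}

Let $\xi,\xi'\in\cX$ have transverse directions $\cL,\cL'$. Then $\xi\cap\cL'$ and $\xi'\cap\cL$ are single points, and we put $[\xi,\xi']=\Omega(\xi\cap\cL',\xi'\cap\cL)$. This pairing is homogeneous of degree one in each variable. Define
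\[
f_{\xi'}(\xi)=\E\,k([\mathbf T\xi,\xi'])\,,\qquad\xi'\in\cX_1\,.
\]
For $\xi,\xi'\in\cX_1$, Cramer's rule writes $[\mathbf T\xi,\xi']$ as a ratio of two polynomials in the potentials. Their coefficients depend continuously on $\xi,\xi'$ and on orthonormal bases of $\cL,\cL'$. Neither polynomial is zero, by transitivity and Lemma \ref{lem-ac}. By compactness and \eqref{poly}, $\log|[\mathbf T\xi,\xi']|$ has uniformly exponential tails.

It follows that $f_{\xi'}(\xi)$ is jointly continuous and at most $Ce^{-c|\log|\xi||}$. Its integral for $dr/r$ along any ray is \eqref{kint}. By Lemma \ref{lem-renewal}, $U_\xi(f_{\xi'})$ is bounded, and
\begin{equation}\label{Ulimit}
U_\xi(f_{\xi'})\longrightarrow\frac1{2\gamma}\int F\qquad\text{as }|\xi|\to\infty,\text{ uniformly in }\xi'\in\cX_1\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm-wire}}
We prove \eqref{goal-wire}. Fix two sites $o,o'$ of the slice $0$, and let $x$ be the translate of $o'$ in the slice $r$. By symmetry we take $r\ge0$. Put $\ell=\lceil u^{1/4}\rceil$. The terms with $r<4\ell$ contribute $O(u^{3/2})$ to both sides of Proposition \ref{prop-pairs}, so let $4\ell\le r\le C_1u$.

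By Lemmas \ref{lem-local} and \ref{lem-small}, the following changes cause a negligible error in $n_{ox}(u)$. We compute $w_o$ and $N_o=\|G\delta_o\|$ in the slices $[-\ell,\ell]$. We compute $w_x$ and $N_x=\|G\delta_x\|$ in the slices $[r-\ell,r+\ell]$. We compute $G(o,x)$ in the slices $[-R,r+R]$, where $R=\lceil u^2\rceil$.

For $0\le n<r$, let $\xi_n$ be the set of all $\hat\psi(n)$, where $\psi(-R-1)=0$ and $H\psi=\delta_o$ on the slices $[-R,n]$. Define $\xi'_n$ in the same way from the right, with $H\psi=\delta_x$ on $[n+1,r+R]$. Apply Green's identity to $G\delta_o$ and $G\delta_x$ on $[-R,n]$. It gives $|G(o,x)|=|[\xi_n,\xi'_n]|$. Moreover $\xi_n=T_n\xi_{n-1}$. Writing $\zeta=\xi'_{r-\ell-1}$, we obtain
\[
e^ut_{ox}=\big|[T_{r-\ell-1}\cdots T_{\ell+1}\xi,\xi']\big|\,,\qquad
\xi=\frac{e^u|\zeta|}{N_oN_x}\,\xi_\ell\,,\quad\xi'=\frac\zeta{|\zeta|}\,.
\]
The triples $(w_o,N_o,\xi_\ell)$ and $(w_x,N_x,\zeta)$ and the matrices in this product are independent. The laws of the two triples do not depend on $r$. Up to a negligible error, we thus have
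\[
n_{ox}(u)=\E\big[w_ow_x\,\Pi^{\,r-2\ell-1-n_0}f_{\xi'}(\xi)\big]\,,
\]
where only the exponent depends on $r$. The sum of these terms over $r$ is bounded.

Next, $\xi_0$ is the graph of $Z_0$ translated by $-(\delta_o,0)$. The vector $(\delta_o,-Z_0\delta_o)$ is orthogonal to this graph, so $(1+\|Z_0\|^2)^{-1/2}\le|\xi_0|\le1$. Since $H_0-Z_0$ is a block of a Green function, \eqref{apriori} shows that $\log|\xi_0|$ is tight. So are $\log N_o$ and the corresponding variables on the right. Hence $\log|\xi|=u+O(\ell)$ with probability tending to $1$.

On this event, by \eqref{ld}, the terms with $|r-u/\gamma|\ge\eps u$ have an exponentially small sum. We may then replace $r^2$ by $(u/\gamma)^2$ and apply \eqref{Ulimit}. The complementary event contributes $o(u^2)$, because $r\le C_1u$ and $U_\xi(f_{\xi'})$ is bounded. Therefore
\[
\frac1{u^2}\sum_{r\ge0}r^2\,n_{ox}(u)\longrightarrow\frac{\E w_o\,\E w_{o'}}{2\gamma^3}\int F\,.
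\]
We sum over $o$, $o'$ and the two signs of $r$, and use Proposition \ref{prop-pairs}. \qed

\section{Flux through the level sets of the Green function}\label{sec-lattice}

In this section $\G=\Z^d$, and $\Theta(x,y)=-\log|G(x,y)|$. We need to count the sites $x$ for which $\Theta(0,x)$ lies in a thin window near $u$.

\subsection{An approximate metric}
Let $Q_n=[-n^2,n^2]^d$ and $\lambda\ge(\log n)^2$. By \eqref{loc} and Lemma \ref{lem-small}, outside an event of probability $Ce^{-c\lambda}$ we have, for all $x,y,z\in Q_n$ and $v\in\Z^d$,
\begin{gather}
\Theta(x,z)\le\Theta(x,y)+\Theta(y,z)+\lambda\,,\label{tri}\\
\Theta(x,y)\le\lambda\ \text{ if }|x-y|\le1\,,\qquad\Theta(x,v)\ge c_0|x-v|-\lambda\,.\label{rough}
\end{gather}
We then say that the potential is \emph{$(n,\lambda)$-regular}. In that case $\Theta(x,y)\le2\lambda(|x-y|+1)$ on $Q_n$.

There is a converse to \eqref{tri}. Let $D$ be a finite set containing $x$ but not $z$. By Green's identity,
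\[
G(x,z)=\sum_{y\in D,\ y'\notin D,\ y\sim y'}\big(G(x,y)G(y',z)-G(x,y')G(y,z)\big)\,.
\]
Suppose that the potential is regular, and that $z$, $D$ and the neighbours of $D$ lie in $Q_n$. Keeping the largest product, we find $y\in D$, adjacent to the complement of $D$, such that
\begin{equation}\label{geo}
\Theta(x,z)\ge\Theta(x,y)+\Theta(y,z)-3\lambda\,.
\end{equation}

These inequalities make the methods of first passage percolation available. For positive Green functions, a shape theorem was proved by Zerner \cite{Ze}. In the next proof, the concentration step follows Talagrand \cite{Ta}, and the estimate of the mean follows Alexander \cite{Al} and Tessera \cite{Te}.

\begin{lemma}\label{lem-shape}
The norm $\|\cdot\|$ exists, and for $|x|\le n$,
\[
\P\big(\big|\Theta(0,x)-\|x\|\big|\ge Cn^{4/5}\big)\le C\exp(-cn^{1/100})\,.
\]
\end{lemma}

\begin{proof}
Let $a(x)=\E\,\Theta(0,x)$. By \eqref{loc} and Lemma \ref{lem-small},
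\[
a(x+y)\le a(x)+a(y)+C\,,\qquad a(x)\ge c|x|-C\,,\qquad\E\,\Theta(0,x)^2\le C(1+|x|)^2\,.
\]
As $a$ is even, subadditivity gives the norm, with $\|x\|-C\le a(x)\le\|x\|+o(|x|)$.

\emph{Concentration.} Let $\lambda=n^{1/100}$ and $R=\lfloor n^{1/3}\rfloor$. For $|y-y'|\le R$, let $\vartheta(y,y')$ be $\Theta(y,y')$ computed in the cube of side $\lambda^2R$ centred at $y$, and truncated to $[-2\lambda,3\lambda R]$. By Lemma \ref{lem-local}, outside an event of probability $Ce^{-c\lambda}$, the potential is regular and $|\vartheta-\Theta|\le1$ for all such pairs in $Q_n$.

Call a chain $x=y_0,\dots,y_N=0$ admissible if
\[
|y_i-y_{i+1}|\le R\,,\qquad N\le C\lambda n/R\,,\qquad|i-j|\le C\lambda(1+|y_i-y_j|/R)\,.
\]
Let $\Xi$ be the minimum of $\sum_i\vartheta(y_i,y_{i+1})$ over admissible chains. On the event above, \eqref{tri} gives $\Theta(0,x)\le\Xi+C\lambda^2n/R$.

Conversely, as long as $|y_i|>R$, choose $y_{i+1}$ by applying \eqref{geo} to $y_i$, $0$ and the ball of radius $R$ about $y_i$. End with one step to $0$. By \eqref{rough}, $\Theta(y_i,0)$ decreases by at least $c_0R/2$ at each step but the last. Since $|\Theta(y,0)-\Theta(y',0)|\le C\lambda(|y-y'|+1)$, this chain is admissible. Hence $|\Theta(0,x)-\Xi|\le C\lambda^2n/R$.

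Group the potentials into cubes of side $\lambda^2R$. Each step depends on boundedly many cubes, and each cube affects at most $C\lambda^3$ steps of an admissible chain. Using the optimal chain for $V$, we get
\[
\Xi(V')\le\Xi(V)+\sum_j\alpha_j(V)\,\one\{V\ne V'\text{ on the cube }j\}\,,\qquad\sum_j\alpha_j^2\le\Delta^2:=C\lambda^6nR\,.
\]
By the convex distance inequality \cite[Theorem 4.1.1]{Ta}, such a function deviates from its median by more than $y$ with probability at most $4e^{-y^2/4\Delta^2}$. Together with the second moment bound, this gives
\begin{equation}\label{conc}
\P\big(|\Theta(0,x)-a(x)|\ge n^{3/4}\big)\le Ce^{-c\lambda}\,.
\end{equation}

\emph{The mean.} Let $\cA_r=\{x:a(x)\le r\}$ with $r$ large, and let $r<a(x)\le2r$. Take $n=Cr$, and a regular potential for which the estimate in \eqref{conc} holds for all pairs of points of $\cA_{2r}$. Applying \eqref{geo} to $D=\cA_r$, we find $y\in\cA_r$ with $a(y)\ge r-C$ and $a(x-y)\le a(x)-r+C_2r^{3/4}$. Thus
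\[
\cA_{2r-C_2r^{3/4}}\subset\cA_r+\cA_r\,.
\]
Set $r_0=r$ and $r_{j+1}=2r_j-C_2r_j^{3/4}$. Then $\cA_{r_j}\subset2^j\operatorname{conv}\cA_r$ and $2^{-j}r_j\ge r-Cr^{3/4}$. Since $\cA_{r_j}/r_j\to\cB$, we conclude that $(r-Cr^{3/4})\cB\subset\operatorname{conv}\cA_r$.

Now let $|x|\le n$, $r=n^{4/5}$ and $j=\lceil\|x\|/(r-Cr^{3/4})\rceil$. By Carath\'eodory's theorem and rounding, $x$ is a sum of at most $j$ points of $\cA_r$ and of a vector of length $O(r)$. So $a(x)\le j(r+C)+Cr\le\|x\|+Cn^{4/5}$.
\end{proof}

\subsection{Thin shells}
Lemma \ref{lem-shape} gives the volume of a shell only when its thickness is much larger than $u^{4/5}$. The same difficulty appears for the boundary of the ball in first passage percolation \cite{DHL}. We go below this scale by showing that the volume gained per unit of level is almost monotone.

\begin{lemma}\label{lem-shell}
Let $\lambda=(\log u)^{200}$. Outside a negligible event, uniformly for $|r-u|\le4\lambda$ and $\lambda^2/2\le h\le3\sqrt u$, the sums over $\{x:r<\Theta(0,x)\le r+h\}$ satisfy
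\[
\sum w_x=\big(d\rho|\cB|+o(1)\big)hu^{d-1}\,,\qquad\sum x_1^2\,w_x=\big((d+2)\rho m+o(1)\big)hu^{d+1}\,.
\]
\end{lemma}

\begin{proof}
We may assume that the potential is $(u,\lambda)$-regular. By Lemma \ref{lem-shape}, with $n=\max(|x-y|,\lambda)$, we may also assume that
\begin{equation}\label{shape}
\big|\Theta(x,y)-\|x-y\|\big|\le C(\lambda+|x-y|^{4/5})\,,\qquad x,y\in Q_u\,.
\end{equation}
Let $\varphi(x)$ be either $u^2$ or $u^2+x_1^2$, so that $|\nabla\log\varphi|\le1/u$. Let $\cD_r=\{x:\Theta(0,x)\le r\}$, and let $\mathcal V(r)$ be the integral of $\varphi$ over the unit cubes centred in $\cD_r$. We study the mean flux
\[
j(r,h)=\frac{\mathcal V(r+h)-\mathcal V(r)}h\,.
\]

Fix $r_0\in[u/2,2u]$ and put $\mathrm d(x)=\min_{y\in\cD_{r_0}}\|x-y\|$ for $x\in\R^d$. For sites $x\in Q_u\setminus\cD_{r_0}$,
\begin{equation}\label{dist}
\big|\Theta(0,x)-r_0-\mathrm d(x)\big|\le C\big(\lambda+\mathrm d(x)^{4/5}\big)\,.
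\end{equation}
The upper bound follows from \eqref{tri} and \eqref{shape} at a nearest point. For the lower bound, apply \eqref{geo} to $D=\cD_{r_0}$. The point $y$ it provides has $\Theta(0,y)\ge r_0-2\lambda$ and $\|x-y\|\ge\mathrm d(x)$.

Let $v(s)\,ds$ be the image of $\varphi\,dx$ under $\mathrm d$. We claim that
\begin{equation}\label{kneser}
v(s')\le(s'/s)^{d-1}e^{C(s'-s)/u}\,v(s)\,,\qquad0<s<s'\,.
\end{equation}
This is a weighted form of Kneser's inequality \cite{Kn}. To prove it, number the points $y_i$ of $\cD_{r_0}$, and assign each $x\in\R^d$ to its nearest point of smallest index. By the triangle inequality, the cell of $y_i$ is star-shaped about $y_i$. In polar coordinates, $v(s)/s^{d-1}$ is the sum over $i$ of the integrals of $\varphi(y_i+se)$ over those directions $e\in\partial\cB$ for which $y_i+se$ is in the cell. These sets of directions decrease with $s$, which gives \eqref{kneser}.

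Now let $r=(1+o(1))u$ and $\lambda^2/4\le h\le u^{0.85}$. Put
\[
h'=h^{1.05}\,,\qquad R=h^{1.1}\,,\qquad r_0=r-R\,.
\]
By \eqref{dist}, for $R/2\le s\le2R$ the quantity $\mathcal V(r_0+s)$ lies between the integrals of $v$ over $[0,s-Ch^{0.88}]$ and $[0,s+Ch^{0.88}]$. Consider the three windows
\[
[r-h-h',r-h]\,,\qquad[r,r+h]\,,\qquad[r+2h,r+2h+h']\,.
\]
The increments of $\mathcal V$ on them are the integrals of $v$ over three disjoint intervals, in the same order. These have the same lengths up to a factor $1+O(h^{-0.12})$, and lie within $O(Rh^{-0.05})$ of $R$. By \eqref{kneser},
\begin{equation}\label{step}
(1-Ch^{-0.05})\,j(r+2h,h')\le j(r,h)\le(1+Ch^{-0.05})\,j(r-h-h',h')\,.
\end{equation}

We iterate each inequality until the width exceeds $u^{0.85}$. The product of the error factors tends to $1$. The final width and the total displacement of $r$ are $O(u^{0.9})$. At this last scale, \eqref{shape} is precise enough, since it places $\cD_r$ between the balls $(r\pm Cu^{4/5})\cB$. We obtain
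\begin{equation}\label{flux}
j(r,h)=(1+o(1))\,\frac d{ds}\Big|_{s=u}\int_{s\cB}\varphi\,.
\end{equation}

It remains to insert the weights. Compute each $w_x$ in the cube of side $\sqrt\lambda$ about $x$. By Lemma \ref{lem-small}, outside a negligible event, this changes all the $w_x$, $x\in Q_u$, by $o(1)$. In a cube of side $\lambda$, the new weights split into $O(\lambda^{d/2})$ families, each made of about $\lambda^{d/2}$ independent variables. By Hoeffding's inequality, outside a negligible event, the mean of $w$ over every such cube in $Q_u$ is $\rho+o(1)$.

Tile $\Z^d$ by cubes of side $\lfloor\lambda\rfloor$. On each of them, $\Theta(0,\cdot)$ varies by $O(\lambda)$ and $\varphi$ by a factor $1+o(1)$. So the tiles which meet a shell lie in a shell thicker by $O(\lambda)$, and the tiles contained in it cover a shell thinner by $O(\lambda)$. As $\lambda=o(h)$, \eqref{flux} gives the asymptotics of $\sum\varphi(x)w_x$ for both choices of $\varphi$. The lemma follows by subtraction.
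\end{proof}

\subsection{Proof of Theorem \ref{thm-lattice}}
We prove \eqref{goal-lattice}. By \eqref{loc}, outside a negligible event, $|\log t_{0x}+\Theta(0,x)|\le2\lambda$ for all $|x|\le C_1u$. Consider
\[
I_x=\int_u^{u+h}k(e^vt_{0x})\,dv\,.
\]
By \eqref{kint}, we always have $0\le I_x\le\frac12\int F$. On the event above, $I_x=\frac12\int F+o(1)$ when $u+4\lambda<\Theta(0,x)\le u+h-4\lambda$, and $I_x$ is negligible unless $u-4\lambda<\Theta(0,x)\le u+h+4\lambda$. By Lemma \ref{lem-shell}, outside a negligible event,
\[
\sum_{|x|\le C_1u}x_1^2\,w_xI_x=\Big(\frac{d+2}2\,\rho m\int F+o(1)\Big)hu^{d+1}\,,\qquad\sum_{|x|\le C_1u}w_xI_x=O(hu^{d-1})\,.
\]
The error bounds are deterministic, and both sums are always polynomially bounded in $u$. We multiply by $w_0$ and take expectations, using $\E w_0=\rho$. Integrating Proposition \ref{prop-pairs} over the window gives \eqref{goal-lattice}. \qed

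\section{Conclusion and opening}\label{sec-conclusion}

The proofs confirm the assumption of Mott which was questioned in \cite{KLM}. The absorption is due to pairs whose tunnelling amplitude is comparable to $\nu$, and these pairs form a shell around the sphere $\|x\|=\log(1/\nu)$. The relevant length is the typical decay length of the Green function, and not the one of its fractional moments.

The main remaining question is to remove the window in Theorem \ref{thm-lattice}. By Proposition \ref{prop-pairs}, one would have to show that the numbers $\log t_{0x}$ near $-u$ are equidistributed on the unit scale. On a wire this is the dilation invariance in Lemma \ref{lem-renewal}, and we have no substitute for it when $d\ge2$. It would also be interesting to find the next term of the expansion on a wire, and to treat continuous Schr\"odinger operators.

\section{Proof of Proposition \ref{prop-pairs}}\label{sec-proof}

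\subsection{Reduction to a torus}
As in \cite{KLM}, we first pass to a finite volume. Let
\[
C_{ox}=\E\iint F(E/\nu,E'/\nu)\,P_{dE}(o,x)\,P_{dE'}(o,x)\,.
\]
After a partition of unity, $F$ is an integral, of finite total mass, of indicators of products of two disjoint intervals. So \eqref{defK} gives $\nu^2K_u(F)=-\frac12\sum x_1^2C_{ox}$, and we can apply \eqref{proj}. The terms with $|x-o|>u^2$ may be dropped. For the others, we may compute $C_{ox}$ on any torus of side at least $u^3$, with an error $O(e^{-cu^3})$. On the torus of side $\lceil u^3\rceil$, \eqref{minami} gives $|C_{ox}|\le C\nu^2u^{6d}$.

Now let $\T$ be the torus of side $L=\lceil u^{10d}\rceil$, with eigenvalues $E_i$ and real orthonormal eigenvectors $\psi_i$. Put
\[
X(x)=\frac L{2\pi}\,e^{2\pi ix_1/L}\,,\qquad X_{ij}=\langle\psi_i,X\psi_j\rangle\,.
\]
We have $|X(x)-X(o)|^2=x_1^2+O(x_1^4/L^2)$. By the bound on $C_{ox}$, using this weight in place of $x_1^2$ changes $K_u(F)$ by $O(1)$. We then restore the distant sites of $\T$, again by \eqref{proj}. Orthogonality and translation invariance give
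\[
K_u(F)=\nu^{-2}L^{-d}\,\E\sum_{i,j}F(E_i/\nu,E_j/\nu)\,|X_{ij}|^2+O(1)\,.
\]
Write $\psi_i\wedge\psi_j(y,x)=\psi_i(y)\psi_j(x)-\psi_i(x)\psi_j(y)$. For $i\ne j$, the sum of its squares over $y$ and $x$ is $2$. Therefore
\begin{gather}
K_u(F)=\frac12\sum_o\sum_{x\in\T\setminus\{o\}}\nu^{-2}\,\E Y_{ox}+O(1)\,,\label{KY}\\
Y_{ox}=\sum_{i,j}F(E_i/\nu,E_j/\nu)\,|X_{ij}|^2\,\big(\psi_i\wedge\psi_j(o,x)\big)^2\,.\notag
\end{gather}

\subsection{Localization of the two modes}
Fix $S=\{o,x\}$, let $r$ be the distance from $o$ to $x$ on $\T$, and let $\E_S$ denote integration over $V_o$ and $V_x$. Put $\ell=u^{1/(4d)}$ and $q=e^{\sqrt\ell}$. We write $\varsigma$ for $e^{-c\ell}$, with a changing constant $c>0$. It absorbs all powers of $q$ and $L$, and it dominates $\nu$.

We use the notation of \eqref{riccati} on $\T$. At energy $0$,
\[
M=\begin{pmatrix}m_o&-\tau\\-\tau&m_x\end{pmatrix}\,,\qquad m_y=V_y-\Gamma_y\,,
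\]
where $\Gamma_o$, $\Gamma_x$, $\tau$ and $\Phi$ do not depend on $V_o$ and $V_x$. Let $\mathcal G$ be the event on which:
\begin{itemize}
\item $\|H_{\T\setminus S}^{-1}\|\le q$;
\item if $r<\ell$, both $\phi_y$ are $O(\varsigma)$ at distance more than $2\ell$ from $o$;
\item if $r\ge\ell$, then $|\tau|\le e^{-cr}$, and each $\phi_y$ is $O(\varsigma)$ at distance more than $\ell/3$ from $y$.
\end{itemize}
This event does not depend on $V_o$ and $V_x$, and its complement is negligible. Indeed, the first property follows from Wegner's estimate and implies $\|M\|\le Cq$. The other two then follow from the decay of $G_\T$ (Lemma \ref{lem-local}) and from the identities
\[
\tau=G_\T(o,x)\det M\,,\qquad\phi_o=m_o\,G_\T\delta_o-\tau\,G_\T\delta_x\,,
\]
together with the similar one for $\phi_x$. By \eqref{minami}, we always have $\E_SY_{ox}\le C\nu^2L^2$. So the complements of the events $\mathcal G$ give a negligible contribution to \eqref{KY}.

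On $\mathcal G$ and for $|E|\le C\nu$, we have $\Phi(E)=\Phi(0)+O(\nu q^2)$. The eigenvalues of $H_\T$ in this interval are the zeros of $\det M(E)$. The normalized eigenvectors are $\Phi(E)\zeta$, with $M(E)\zeta=0$ and $|\zeta|\le1$.

If $r<\ell$, these eigenvectors are $O(\varsigma)$ beyond distance $2\ell$ from $o$, so $|X_{ij}|\le C\ell$ for $i\ne j$. By \eqref{minami}, such sites contribute $O(\ell^{d+2})=O(u)$ to \eqref{KY}. Their contribution to $\sum x_1^2n_{ox}$ is $O(u)$ as well.

\subsection{Flux of double explosions}
Let $r\ge\ell$ and $\mathsf D=\operatorname{diag}(\|\phi_o\|,\|\phi_x\|)$. On $\mathcal G$, the columns of $\Phi(E)\mathsf D^{-1}$ are orthonormal up to $O(\varsigma)$. Integrating $M'=-\Phi^T\Phi$, we find
\[
\mathsf D^{-1}M(E)\,\mathsf D^{-1}=\mathsf H-E+O(\nu\varsigma)\,,\qquad\mathsf H=\begin{pmatrix}\epsilon_o&-t\\-t&\epsilon_x\end{pmatrix}\,,
\]
where $\epsilon_y=(V_y-\Gamma_y)/\|\phi_y\|^2$ and $t=\tau/\det\mathsf D$. Let $e_\pm$ and $v_\pm$ be the eigenvalues and unit eigenvectors of $\mathsf H$.

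The two eigenvalues of the left hand side strictly decrease with $E$, so there are at most two explosions $E_\pm$ in the interval. Suppose that $(E_-,E_+)/\nu$ or $(e_-,e_+)/\nu$ is in the support of $F$. Then both explosions occur, $E_\pm=e_\pm+O(\nu\varsigma)$, and $e_+-e_-\ge c\nu$. Up to signs, the kernel vectors thus satisfy $\mathsf D\zeta_\pm=v_\pm+O(\varsigma)$. It follows that
\[
\big(\psi_-\wedge\psi_+(o,x)\big)^2=\det(\zeta_-,\zeta_+)^2=\frac{1+O(\varsigma)}{(\det\mathsf D)^2}\,.
\]
The matrix $\mathsf D^{-1}\Phi^TX\Phi\,\mathsf D^{-1}$ has diagonal entries $X(y)+O(\ell)$, $y\in S$, and off-diagonal entries $O(\varsigma)$. Moreover $|v_-(o)v_+(o)|=|t|/(e_+-e_-)$. Hence
\[
(\det\mathsf D)^2\,Y_{ox}=\big(|X(x)-X(o)|^2+O(\ell r)\big)\,F\Big(\frac{e_-}\nu,\frac{e_+}\nu\Big)\frac{t^2}{(e_+-e_-)^2}+O(\varsigma)\,\one_{\|\mathsf H\|\le C\nu}\,.
\]

We now integrate over $V_o$ and $V_x$. We have $dV_o\,dV_x=(\det\mathsf D)^2\,d\epsilon_o\,d\epsilon_x$, so the determinants cancel. Only the values $V_y=\Gamma_y+O(\nu q^2)$ contribute. Therefore, on $\mathcal G$,
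\begin{equation}\label{EY}
\nu^{-2}\,\E_SY_{ox}=\big(|X(x)-X(o)|^2+O(\ell r)\big)\,p_op_x\,k(t/\nu)+O(\varsigma)\,,
\end{equation}
where $p_y$ lies between the infimum and the supremum of $p$ within $C\nu q^2$ of $\Gamma_y$. Since $|t|\le e^{-cr}$, the sites with $r>C_1u$ have a negligible total contribution. For $\ell\le r\le C_1u$, the first factor is $x_1^2+O(u^{5/4})$.

It remains to return to $\G$. Outside a negligible event, $|m_o|,|m_x|\ge1/q$. We have
\[
\frac1{G_\T(o,o)}=m_o-\frac{\tau^2}{m_x}\,,\qquad G_\T\delta_o=\frac{m_x\phi_o+\tau\phi_x}{\det M}\,,
\]
and the same formulas with $o$ and $x$ exchanged. By Lemma \ref{lem-local}, we may also assume that $G_\T\delta_y$ and $G\delta_y$ differ by $O(e^{-cL})$. Together these give
\[
A_y=\Gamma_y+O(\varsigma)\,,\qquad t_{ox}=(1+O(\varsigma))\,|t|+O(e^{-cL})\,.
\]
As $k$ is even and Lipschitz with compact support, $k(t/\nu)=k(e^ut_{ox})+O(\varsigma)$. By \eqref{osc}, $\E|p_y-w_y|$ is negligible. So the expectation of \eqref{EY} on $\mathcal G$ is $(x_1^2+O(u^{5/4}))\,n_{ox}(u)$, up to a negligible error. Summing in \eqref{KY} ends the proof. \qed

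\appendix
\section{Green function properties}\label{app}

We recall some standard estimates. They hold on $\G$, on a torus, and on their subgraphs $\Lambda$. For $s<1$ and any $z$, non-real if $\Lambda$ is infinite, we have \cite{AM}
\begin{equation}\label{apriori}
\E|G_\Lambda(x,y;z)|^s\le C_s\,.
\end{equation}
For finite $\Lambda$, Wegner's estimate \cite{We} gives $\P(\|H_\Lambda^{-1}\|\ge q)\le C|\Lambda|/q$. Minami's estimate \cite{Mi} states that $\E_S\det\Im G_\Lambda(z)|_S\le\pi^2\|p\|_\infty^2$ for $S=\{x,y\}$. It implies that, for any interval $I$,
\begin{equation}\label{minami}
\E_S\sum_{E_i,E_j\in I}\big(\psi_i\wedge\psi_j(x,y)\big)^2\le C|I|^2\,,\qquad\E\,\#\{i\ne j:E_i,E_j\in I\}\le C|I|^2|\Lambda|^2\,.
\end{equation}
Finally, let $Q$ be a real polynomial of bounded degree in a bounded number of potentials, with some coefficient of modulus at least $1$. Then \cite{CW}
\begin{equation}\label{poly}
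\P(|Q|\le\eps)\le C\eps^c\,.
\end{equation}

\begin{lemma}\label{lem-local}
Let $\Lambda$ be a box or a torus which coincides with $\G$, potentials included, within distance $r+1$ of $x$. For $\Re z\in J$,
\[
\E\big|G_\Lambda(x,y;z)-\one_{|x-y|\le r}\,G(x,y;z)\big|^{s_0/2}\le Ce^{-cr}\,.
\]
The function $G(x,y;z)$ extends to $z\in J$, continuously in probability, and this bound and \eqref{loc} remain true there. On a torus of side $L$, we have $\E|G_\T(x,y;z)|^{s_0/2}\le Ce^{-c|x-y|}$. For intervals $I$ with endpoints in $J$,
\begin{equation}\label{proj}
\E|P_I(o,x)|+\E|P^\T_I(o,x)|\le Ce^{-c|x-o|}\,,\qquad\E|P_I(o,x)-P_I^\T(o,x)|\le Ce^{-cL}\,,
\end{equation}
the second bound being for $|x-o|\le L/4$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of the ball of radius $r$ about $x$. Then $(H_\Lambda-z)\chi G\delta_x-\delta_x$ is supported near the sphere, and is bounded by the values of $G\delta_x$ there. Apply $G_\Lambda$, and use \eqref{loc}, \eqref{apriori} and the Cauchy--Schwarz inequality. This gives the first bound and the decay on the torus. The extension follows because $G_\Lambda$ is almost surely continuous at any given real point.

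For \eqref{proj} we argue as in \cite{AG}. Write $\operatorname{sgn}(H-E)=\frac2\pi\int_0^\infty\Re G(E+i\eta)\,d\eta$. The integrand is bounded by $C\min(\eta^{-1},\eta^{-2})$, whose power $1-s_0/2$ is integrable. The remaining power $s_0/2$ is estimated as above.
\end{proof}

\begin{lemma}\label{lem-small}
Each of the following events has probability at most $C\eps^c$, uniformly in the sites and in $a\in\R$:
\[
|A_x-a|<\eps\,;\qquad|G(x,y)|<\eps\ \text{ with }|x-y|\le1\,;\qquad|G(x,z)|<\eps\,|G(x,y)G(y,z)|\,.
\]
The same holds at every energy in $J$. Moreover
\begin{equation}\label{osc}
\E\sup_{|a-A_x|\le\eps}|p(a)-w_x|\le C\eps^c\,,
\end{equation}
and computing $w_x$ in a box of radius $r$ about $x$ changes it by $O(e^{-cr})$ in $L^1$.
\end{lemma}

\begin{proof}
It is enough to bound the three probabilities in large boxes. For a set $N$ of bounded size, the Green function on $N$ is $(V_N-\Gamma)^{-1}$, where $\Gamma$ does not depend on $V_N$. By \eqref{apriori}, $\P(\|\Gamma\|>y)\le Cy^{-c}$. This already treats $G(x,x)$.

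Remove the site $x$, and let $N$ be the set of its neighbours. Then $A_x$ is the sum of the entries of $(V_N-\Gamma)^{-1}$. So $(A_x-a)\det(V_N-\Gamma)$ is a polynomial in $V_N$. The product of all the variables has coefficient $-a$, and the product omitting $V_v$ has coefficient $1+a\Gamma_{vv}$. One of them is at least $1/(2+2|\Gamma_{vv}|)$ in modulus, and \eqref{poly} applies.

For $x\sim y$, remove both sites and let $N$ be the set of their neighbours. Then $G(x,y)=\tau/\det M$, where $\tau-1$ is a sum of entries of $(V_N-\Gamma)^{-1}$. In $\tau\det(V_N-\Gamma)$, the product of all the variables has coefficient $1$. So \eqref{poly} applies again.

For the third event, the case $y\in\{x,z\}$ is \eqref{apriori}. Otherwise put $\zeta=V_y-A_y=1/G(y,y)$. By the rank one perturbation formula, the quantities
\[
\zeta G(x,y)\,,\qquad\zeta G(y,z)\,,\qquad G(x,z)-\zeta G(x,y)G(y,z)
\]
do not depend on $V_y$. If the first two are non-zero, then $G(x,z)/(G(x,y)G(y,z))=\zeta(1+b\zeta)$, with $b$ independent of $V_y$. Its modulus is at least $\frac12\min(|\zeta|,|\zeta+1/b|)$, and we integrate over $V_y$.

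Finally, the supremum in \eqref{osc} is at most the variation of $p$ on $[A_x-\eps,A_x+\eps]$. So \eqref{osc} follows from the first bound and Fubini's theorem. The last claim follows from \eqref{osc}, Lemma \ref{lem-local} and the bound on $G(x,x)$.
\end{proof}

\end{document}
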